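# Reed–Solomon decoding beyond the Johnson radius in small characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reed–Solomon codes were recently shown to be list decodable up to capacity when the characteristic exceeds the dimension. Over binary extension fields, by contrast, lists can be superpolynomial. We prove positive results that cover these fields and every evaluation set. At any constant distance from capacity, every Reed–Solomon code over every field has lists of size $2^{o(n)}$, and over fields of size at most $2^{\sqrt n}$ the list can be computed in time $2^{o(n)}$. We also decode a constant fraction beyond the Johnson radius in polynomial time, with constant list size. This holds in characteristic 2 at every rate in $(1/4,2/5]$, and at every rate other than $1/4$ once the characteristic exceeds a constant depending on the rate.

## 1. Introduction

Fix a field $F$, a set $\Omega\subseteq F$ of size $n$, a received word $(y_\alpha)_{\alpha\in\Omega}$, and integers $1\le k<A\le n$. The *list* and the *gap to capacity* are
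$$\mathcal L=\{P\in F[x]:\ \deg P\le k,\ \ P(\alpha)=y_\alpha\text{ for at least }A\text{ points }\alpha\},\qquad \varepsilon=\frac{A-k}{n}.$$

### Previous work

Lin, Al-Naffouri and Han [1] stress that binary extension fields are the main case in applications. They brought the fastest known bound for decoding up to half the minimum distance to these fields. For decoding from more errors, these fields again lag behind.

* Guruswami and Sudan [2] compute $\mathcal L$ in polynomial time, in any characteristic, when $A>\sqrt{kn}$. This is the Johnson bound.
* Brakensiek, Chen, Putterman, Zhang and Zheng [3] and Jeronimo [4] reach every constant $\varepsilon>0$, with list size $n^{O(1)}$ and time $q^{O(1)}$ over $\mathbb F_q$. They need the characteristic to exceed the dimension. The exposition [5] also describes Gabizon's linear bound on the list size in a range beyond Johnson, again in large characteristic.
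* These results are false in fixed characteristic. Zhu [6] constructs superpolynomial lists over binary extension fields at every fixed rate, with constant $\varepsilon$. Alrabiah, Goyal and Guruswami [7] obtain superpolynomial lists just beyond the Johnson radius at certain constant rates.
* Random or specially constructed evaluation sets have small lists beyond Johnson [9, 10]. These results supply no decoder.

For arbitrary evaluation sets in fixed characteristic, at a constant fraction beyond the Johnson radius, I know of no earlier bound better than $2^{O(n)}$ on either list size or decoding time.

### Results

**Theorem 1 (list size).** Let $K=k+1$ and $r=\min\{K,\lceil 6K/(\varepsilon\ln K)\rceil\}$. For every field, evaluation set and received word,
$$|\mathcal L|\le\binom Kr\binom nr .$$
In particular, $|\mathcal L|\le\exp(O(n\log\log n/\log n))$ for constant $\varepsilon$, and $|\mathcal L|\le 2^{o(n)}$ whenever $\varepsilon\log n\to\infty$.

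**Theorem 2 (decoding up to capacity).** If $F=\mathbb F_q$ with $q\le2^{\sqrt n}$, then $\mathcal L$ can be computed deterministically in time
$$\exp\left(O\left(\frac{n(\log\log n)^2}{\varepsilon\log n}\right)\right).$$

**Theorem 3 (polynomial time beyond Johnson).** Let $R\in(0,1)$ and $p=\operatorname{char}F$. Suppose that either

1. $R\ne1/4$, and $p=0$ or $(p+1)(\sqrt R-R)>5/4$; or
2. $p=2$ and $1/4<R\le2/5$.

There are $\delta>0$ and $L_0$, depending only on $R$, such that $|\mathcal L|\le L_0$ whenever $k\le Rn$ and $A\ge(\sqrt R-\delta)n$. Over $\mathbb F_q$ the list can be computed in randomized time $\operatorname{poly}(n,\log q)$, and deterministically if $p$ is fixed.

For example, Theorem 3 covers rate $1/3$ over every binary extension field, and rate $1/2$ in every characteristic $p\ge7$.

### Sharpness and limits

The threshold $1/\log n$ in Theorem 1 has the right order. Group the polynomials $\prod_{\alpha\in S}(x-\alpha)$, $|S|=A$, by their coefficients above degree $k$. Some class gives a list of size at least $\binom nA q^{-\varepsilon n}$. At constant rate and $q=n^{O(1)}$, this is $2^{\Omega(n)}$ when $\varepsilon\le c/\log n$ for a small constant $c$.

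Theorem 3 needs some condition linking $p$ and $R$, as the subspace polynomials of [8] show. Take $\Omega=\mathbb F_n$ and define $P_c$ by $P_c^p+x=\operatorname{Tr}(cx)/c$, for $c\ne0$. These $(n-1)/(p-1)$ polynomials have degree $n/p^2$ and agree with $(-x)^{1/p}$ at $n/p$ points. So the conclusion fails at $R=p^{-2}$. Hence the endpoint $1/4$ in (2) is sharp, and the constant $5/4$ in (1) cannot be lowered below $1$.

I do not close the gap between Theorem 1 and the lower bounds of [6, 7]. The constant $\delta$ is small and not optimized. Polynomial-time decoding beyond Johnson at rate $1/2$ in characteristic 2 remains open.

### Methods and credit

We use the hidden-derivative interpolation of [3]. That work then solves a differential equation, which is the step that fails in small characteristic. We show instead that the interpolant vanishes at each list element with multiplicity almost equal to its degree. Bézout's theorem then loses very little at each intersection.

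The harmonic sum that drives the argument also appears in [3] and in Demailly's work on jet differentials [11]. Section 5 borrows ideas from Faltings's product theorem [12] and from the zero-pattern bound of Rónyai, Babai and Ganapathy [13]. Section 6 follows Bogomolov's strategy [14] of passing from a differential equation to a foliation on a surface.

## 2. Preliminaries

All higher derivatives are Hasse derivatives, so $P(x+z)=\sum_jP^{[j]}(x)z^j$. The *$D$-jet* of $P$ at $\beta$ is $(P^{[0]}(\beta),\dots,P^{[D-1]}(\beta))$.

Varieties are taken over an algebraically closed field. For irreducible $\Gamma$, we write $\operatorname{mult}_\Gamma$ for multiplicity at a general point of $\Gamma$. For a polynomial $g$, this is the least order of a derivative of $g$ that does not vanish identically on $\Gamma$. A derivative of order $t$ lowers multiplicities by at most $t$ and lowers the degree by at least $t$.

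We use two standard facts.

**Fact A (Bézout with multiplicities).** Let $\mathbb A^d$ be open in a projective variety with a very ample line bundle $H$, and measure degrees by $H$. Let the polynomial $g$ extend to a section of $H^m$ and not vanish identically on an irreducible $V\subseteq\mathbb A^d$. Its divisor $\sum n_WW$ on $V$ satisfies
$$\sum n_W\deg W\le m\deg V,\qquad \sum n_W\operatorname{mult}_\Gamma W\ge\operatorname{mult}_\Gamma g\cdot\operatorname{mult}_\Gamma V .$$
The second inequality is [15, Cor. 12.4], after cutting by general hyperplanes.

**Fact B (Chardin [16]).** Suppose $T\subseteq\mathbb A^d$ is covered by irreducible varieties of dimension at most $s$ and total degree at most $\Delta$. Then the polynomials of degree at most $t$ give a space of functions on $T$ of dimension at most $\Delta\binom{t+s}s$.

For a finite family $\mathcal G$ of irreducible varieties, put
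$$\rho_v=\sup_V\frac1{\deg V}\sum_{\Gamma\in\mathcal G}\deg\Gamma\cdot\operatorname{mult}_\Gamma V,$$
where $V$ ranges over irreducible varieties of dimension $v$. Fact A immediately gives the following.

**Lemma 4.** Let $v\ge1$ and $\theta>0$. Suppose that every irreducible $V$ of dimension $v$ containing a member of $\mathcal G$ admits $g$ and $m\ge1$ as in Fact A, with $\operatorname{mult}_\Gamma g\ge\theta m$ for all $\Gamma\in\mathcal G$ contained in $V$. Then $\rho_v\le\rho_{v-1}/\theta$.

**Lemma 5 (reduced bases).** Let $\mathcal M\subseteq F[x]^r$ be a submodule of finite codimension $c$ over $F$. Give $x$ weight $1$ and the $i$-th unit vector weight $s_i$. Then $\mathcal M$ has a basis whose weighted degrees sum to $c+\sum s_i$.

*Proof.* Order terms by weight, breaking ties by position. For each $i$, choose an element of $\mathcal M$ whose leading term is $x^{c_i}$ in position $i$, with $c_i$ minimal. Division shows that these elements form a basis and that $c=\sum c_i$. ∎

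Our modules contain a known power of $\prod_\alpha(x-\alpha)$ times $F[x]^r$, so such a basis can be found by linear algebra.

## 3. An interpolant of nearly maximal multiplicity

**Proposition 6.** Let $D\ge1$, let $\beta\notin\Omega$ lie in an extension $F'$ of $F$, and fix any monomial order on $F'[Y_0,\dots,Y_{D-1}]$. There are a nonzero polynomial $Q$ in this ring and a real $\lambda>0$ such that:

* (a) the leading exponent $e$ of $Q$ satisfies $\lambda\le(j+1)e_j\le2\lambda$ for all $j$;
* (b) at the $D$-jet at $\beta$ of every $P\in\mathcal L$, the multiplicity of $Q$ is at least $\deg Q-3\lambda/\varepsilon$.

One can compute $\lambda$, and $Q$ as a product of polynomials of degree $O(D^2)$, in $\operatorname{poly}(n)(2D)^{O(D)}$ field operations.

By (a), $\deg Q\ge\lambda\ln D$. The multiplicity in (b) is therefore at least $(1-3/(\varepsilon\ln D))\deg Q$.

*Proof.* Write $|f|=\sum f_j$ and $\operatorname{wt}f=\sum jf_j$. For integers $M,N\ge0$, let
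$$\mathcal W=\{f\in\mathbb N^D:\ |f|\le M,\ \operatorname{wt}f\le N\}.$$
Let $\mathcal M$ be the module of all $G=\sum_{f\in\mathcal W}G_f(x)Y^f$ such that, for each $\alpha\in\Omega$,
$$G(\alpha+T;\ y_\alpha+Tg_0,\ g_0+Tg_1,\ \dots,\ g_{D-2}+Tg_{D-1})\equiv0\pmod{T^M}.\tag{1}$$
Here the $g_j$ are indeterminates.

*Step 1: counting conditions.* If $T^tg^f$ occurs in the expansion of $Y^{f'}$, then
$$|f|\le|f'|,\qquad\operatorname{wt}f\le\operatorname{wt}f',\qquad|f|+\operatorname{wt}f\le t+\operatorname{wt}f'.$$
These inequalities hold for each single variable $Y_j$, and they add over products. Multiplying by a polynomial in $T$ only increases $t$.

So the coefficients that must vanish in (1) are those of $T^tg^f$ with $f\in\mathcal W$ and $|f|+\operatorname{wt}f-N\le t<M$. There are at most
$$c_{M,N}=\sum_{f\in\mathcal W}\big((M-|f|)+(N-\operatorname{wt}f)\big)$$
of them. By Lemma 5, $\mathcal M$ has a basis $(G_l)$ with $\sum_l\deg_xG_l\le nc_{M,N}$.

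*Step 2: multiplicity.* Let $G\in\mathcal M$ and $P\in\mathcal L$. Let $\Lambda$ be the product of $x-\alpha$ over exactly $A$ agreement points of $P$. With new indeterminates $Z_j$, make the substitution defined by
$$\sum_jY_jz^j\equiv P(x+z)+\Lambda(x+z)\sum_jZ_jz^j\pmod{z^D}.\tag{2}$$
Let $\alpha$ be a root of $\Lambda$ and $T=x-\alpha$. The right side of (2) has the form $y_\alpha+(T+z)\sum_jg_jz^j$ with $g_j\in F[x,Z]$. By (1), the substituted polynomial $\widetilde G(x,Z)$ is therefore divisible by $\Lambda^M$.

The part of $\widetilde G$ of degree $i$ in $Z$ has $x$-degree at most $\deg_xG+k(M-i)+Ai$. It vanishes if this is less than $AM$, that is, if $i<M-\deg_xG/(\varepsilon n)$.

Since $\Lambda(\beta)\ne0$, at $x=\beta$ the substitution (2) is an invertible affine change of variables, and $Z=0$ corresponds to the jet of $P$. Hence $G(\beta;Y)$ has multiplicity at least
$$M-\frac{\deg_xG}{\varepsilon n}\tag{3}$$
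at that jet.

*Step 3: taking a product.* The module $\mathcal M$ contains $\prod_\alpha(x-\alpha)^M\,Y^f$ for every $f\in\mathcal W$. So the $G_l(\beta;Y)$ form a basis of the span of these monomials. Sort them by increasing $\deg_xG_l$. Subtract multiples of earlier ones from later ones until the leading monomials are distinct. This preserves the bounds (3).

The product of the resulting polynomials has leading exponent $\sum_{f\in\mathcal W}f$ and degree at most $M|\mathcal W|$. Its multiplicity at the jet of each $P\in\mathcal L$ is at least $M|\mathcal W|-c_{M,N}/\varepsilon$.

*Step 4: averaging.* Let $Q$ be the product of these products over all $M+N=W$, where $W=3D(D+2)$. Put $\sigma_1=M-|f|$ and $\sigma_2=N-\operatorname{wt}f$. The triples $(M,N,f)$ then correspond to the points of
$$\mathcal T=\Big\{(\sigma_1,\sigma_2,f)\in\mathbb N^{D+2}:\ \sigma_1+\sigma_2+\sum_j(j+1)f_j=W\Big\}.$$
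Let $\sigma=\sum_{\mathcal T}\sigma_1=\sum_{\mathcal T}\sigma_2$. Then $e_j=\sum_{\mathcal T}f_j$, and the multiplicities in (b) are at least $\deg Q-2\sigma/\varepsilon$.

Fix all coordinates except $\sigma_1$ and $f_j$, so that $S=\sigma_1+(j+1)f_j$ is fixed. The mean of $\sigma_1-(j+1)f_j$ is then $S\bmod(j+1)$, which lies in $[0,j]$. Thus
$$\sigma-j|\mathcal T|\le(j+1)e_j\le\sigma.$$
The upper bound gives $W|\mathcal T|\le(D+2)\sigma$, so $D|\mathcal T|\le\sigma/3$. Now $\lambda=2\sigma/3$ satisfies (a) and (b). The operation count follows from $|\mathcal T|\le(2D)^{O(D)}$. ∎

## 4. Proof of Theorem 1

We may assume that $F$ is algebraically closed. Identify polynomials of degree at most $k$ with $\mathbb A^K$. Use ordinary degrees and $\mathcal G=\mathcal L$, so that $|\mathcal L|=\rho_K$.

### Large dimensions

We claim that $\rho_v\le\frac v{v-r}\rho_{v-1}$ for $r<v\le K$.

Let $V$ be irreducible of dimension $v$, with generic point $\mathbf P\in F(V)[x]$. Let $\beta$ be transcendental over $F(V)$. Let $J$ be the set of $j<K$ for which $\mathbf P^{[j]}(\beta)$ is transcendental over the field generated over $F(\beta)$ by the lower derivatives. Then $v(t)=|J\cap[0,t)|$ is the transcendence degree of the $t$-jet.

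By Hermite interpolation, the $t$-jets at $\lceil K/t\rceil$ independent transcendental points determine $\mathbf P$. So $v\le\lceil K/t\rceil v(t)$, and $v(t)\ge vt/(2K)$ for $t\le K$. Partial summation gives
$$\sum_{j\in J}\frac1{j+1}=\sum_{t=1}^{K-1}\frac{v(t)}{t(t+1)}+\frac{v(K)}K\ge\frac{v\ln K}{2K}.\tag{4}$$

Apply Proposition 6 with $D=K$, $F'=F(\beta)$, and the lexicographic order in which higher indices dominate. Let $Q'$ be the derivative of $Q$ of order $e_j$ in each $Y_j$ with $j\notin J$. Its leading monomial is $\prod_{j\in J}Y_j^{e_j}$.

A polynomial whose leading monomial involves only variables indexed by $J$ is nonzero at the jet of $\mathbf P$. To see this, induct on the highest variable that occurs. That variable appears in the leading monomial, so its value is transcendental over the lower ones. The leading coefficient with respect to it is nonzero at the jet by induction.

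Put $m=\deg Q'$. By (a) and (4), $m\ge\lambda v\ln K/(2K)$. By (b), the multiplicity of $Q'$ at the jet of each list element is at least
$$m-3\lambda/\varepsilon\ge m(1-r/v).$$

Compose $Q'$ with the linear jet map, clear denominators, and expand in powers of $\beta$. Each coefficient is a polynomial on $\mathbb A^K$ over $F$, with the same degree and multiplicity bounds. At least one coefficient does not vanish on $V$. Lemma 4 proves the claim. Multiplying over $v$ gives $\rho_K\le\binom Kr\rho_r$.

### Small dimensions

It remains to prove $\rho_r\le\binom nr$. Given $h$ affine hyperplanes, call $P\in V$ a *vertex* of $V$ if it is isolated in the intersection of $V$ with those hyperplanes that pass through $P$. We show by induction on $h$ that, for irreducible $V$ of dimension $v$,
$$\sum_{P\text{ a vertex}}\operatorname{mult}_PV\le\binom hv\deg V.$$

This is clear if $v=0$ or $h=0$. Otherwise consider the last hyperplane. If it contains $V$, delete it. If not, the vertices off it contribute at most $\binom{h-1}v\deg V$. A vertex on it is a vertex, for the remaining hyperplanes, of every component of the hyperplane section that contains it. By Fact A, these vertices contribute at most $\binom{h-1}{v-1}\deg V$. This completes the induction.

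Since $A>k$, each list element in $V$ is a vertex for the $n$ hyperplanes $P(\alpha)=y_\alpha$. ∎

## 5. Proof of Theorem 2

We confine short jets of list elements to varieties of small dimension and degree. Linear algebra on products of these sets then finds the agreement patterns.

Put $C=3/\varepsilon$ and $b=\lfloor\varepsilon\ln n/(16\ln\ln n)\rfloor$. If $n$ is bounded or $b<7$, trying all $(k+1)$-subsets of $\Omega$ meets the time bound. Otherwise put $\ell=\lceil Cb\rceil$ and $D=b^\ell$. Then $D\le n^{1/4}$ and $Cb\le\ln n$, so it suffices to achieve time $(Cb)^{O(n/b)}$.

Replace $F$ by $\mathbb F_{q^2}$, which has at least $n$ elements outside $\Omega$. At the end, discard polynomials not defined over $\mathbb F_q$.

### 5.1 Choosing a scale

Fix $\beta\in F\setminus\Omega$. Let block $0$ be $\{Y_0\}$, and let block $i$ be $\{Y_j:b^{i-1}\le j<b^i\}$ for $1\le i\le\ell$. Order monomials by comparing the highest block first, using graded lexicographic order within each block. Take $Q,e,\lambda$ from Proposition 6. Let $e^{(i)}$ be the part of $e$ in block $i$, and put $m_i=|e^{(i)}|$.

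Set $Q_\ell=Q$, and let $Q_{i-1}$ be the coefficient of $Y^{e^{(i)}}$ in $Q_i$. The polynomial $Q_i$ involves only the first $b^i$ variables and has degree $m_i$ in block $i$. Hence $Q_{i-1}$ is a derivative of $Q_i$ of order $m_i$. For $z\in F^{b^i}$, define
$$\xi_i(z)=m_i+\operatorname{mult}_zQ_{i-1}-\operatorname{mult}_zQ_i\ \ge0,$$
$$T_{\beta,i}=\{z\in F^{b^i}:\ \operatorname{mult}_zQ_i\ge\deg Q_i-C\lambda,\ \ \xi_i(z)\le\lambda/b\}.$$
These sets can be listed by exhaustive search in time $\exp(O(n^{3/4}))$. Indeed, multiplicities add and leading coefficients multiply over the factors of $Q$.

**Lemma 7.** For each $P\in\mathcal L$ there is an $i\in\{1,\dots,\ell\}$ such that the $b^i$-jet of $P$ at $\beta$ lies in $T_{\beta,i}$.

*Proof.* Differentiation does not increase degree minus multiplicity, so the first condition holds for every $i$. At the jet of $P$, the sum telescopes:
$$\sum_{i=1}^\ell\xi_i=\sum_{i=1}^\ell m_i+\operatorname{mult}Q_0-\operatorname{mult}Q\le|e|-\operatorname{mult}Q\le C\lambda.$$
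Some term is at most $C\lambda/\ell\le\lambda/b$. ∎

### 5.2 A small cover

**Lemma 8.** Put $d=b^i$ and $d_0=d/b$. The set $T_{\beta,i}$ is covered by irreducible varieties of dimension at most $6d_0$ and total degree $(Cb)^{O(d_0)}$.

*Proof.* Put $m=m_i$ and $\tau=\lambda/d$, so that $\lambda/b=\tau d_0$. By Proposition 6(a), every exponent in $e^{(i)}$ is at least $\tau$, and $\lambda/b\le m\le2\lambda b$. Call the first $d_0$ variables *low*.

*Step 1: one polynomial for each class.* On $T_{\beta,i}$, the value $\operatorname{mult}_zQ_{i-1}$ lies within $C\lambda$ of $\deg Q_{i-1}$. Split $T_{\beta,i}$ into $O(Cb)$ classes, on each of which this value lies in an interval $[o-\lambda/b,\,o]$. It suffices to cover one nonempty class.

Let $G$ be a general linear combination, over $\overline F$, of the derivatives of $Q_i$ in the low variables whose orders lie in this interval. Every block-$i$ monomial of $G$ is at most $Y^{e^{(i)}}$ in our order. The coefficient of $Y^{e^{(i)}}$ is the same combination of derivatives of $Q_{i-1}$, so it is nonzero at every point $z$ of the class. Also,
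$$\operatorname{mult}_zG\ge\operatorname{mult}_zQ_i-o\ge m-2\tau d_0,\tag{5}$$
$$\deg G\le\deg Q_i-o+\lambda/b\le m+2C\lambda.\tag{6}$$

*Step 2: a derivative that does not vanish.* Let $V\subseteq\mathbb A^d$ be irreducible and meet the class. Project $V$ to the low variables. The generic fibre is defined by a prime ideal $\mathfrak p$ in the block-$i$ variables, of dimension at least $\dim V-d_0$. Over the function field of the image, $G$ has leading monomial $Y^{e^{(i)}}$.

The initial ideal of $\mathfrak p$ has the same dimension as $\mathfrak p$. So there is a set $J$ of at least $\dim V-d_0$ block variables such that no monomial in them lies in the initial ideal. Differentiate $G$ to order $e_j$ in each remaining block variable. The result $G_V$ has leading monomial $\prod_{j\in J}Y_j^{e_j}$, so it does not vanish on $V$. It is a derivative of order $m-m_V$ and has block degree $m_V$, where
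$$m_V=\sum_{j\in J}e_j\ge\tau(\dim V-d_0).$$
In particular,
$$\operatorname{mult}_VG\le m-\tau(\dim V-d_0).\tag{7}$$

*Step 3: the cover.* For each $z$ in the class, choose an irreducible $\Gamma\ni z$ that maximizes
$$\operatorname{mult}_\Gamma G+\tfrac\tau2\dim\Gamma.$$
Comparing with $\Gamma=\{z\}$, and using (5) and (7), gives
$$\dim\Gamma\le6d_0,\qquad\operatorname{mult}_\Gamma G\ge m-5\tau d_0.\tag{8}$$

*Step 4: its degree.* Fix $s\le6d_0$, and let $\mathcal G$ be the set of chosen varieties of dimension $s$. Compactify $\mathbb A^d$ as $\mathbb P^{d_0}\times\mathbb P^{d-d_0}$, with $H=\mathcal O(w,1)$ and $w=\lceil1+2Cb\rceil$. Clearly $\rho_s\le1$. Let $V$ have dimension $v>s$ and contain some $\Gamma\in\mathcal G$.

* Suppose $v\le6d_0$. Take a derivative of $G$ of order $\operatorname{mult}_VG$ that does not vanish on $V$. By (6), it is a section of $H^m$. By the maximality in Step 3, its multiplicity along each such $\Gamma$ is at least $\tau(v-s)/2$. Lemma 4 gives $\rho_v\le\frac{4bd}{v-s}\rho_{v-1}$.
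* Suppose $v>6d_0$. Then $m_V\ge\lambda/b$ and $\deg G_V\le m_V+2C\lambda$, so $G_V$ is a section of $H^{m_V}$. By (8), its multiplicity along each such $\Gamma$ is at least $m_V-5\tau d_0\ge m_V(v-6d_0)/v$. Lemma 4 gives $\rho_v\le\frac v{v-6d_0}\rho_{v-1}$.

The whole space has $H$-degree $\binom d{d_0}w^{d_0}$. Therefore
$$\sum_{\Gamma\in\mathcal G}\deg_H\Gamma\le\binom d{d_0}w^{d_0}\binom d{6d_0}\frac{(4bd)^{6d_0-s}}{(6d_0-s)!}\le(Cb)^{O(d_0)},$$
where we used $d=bd_0$ and $d_0^t/t!\le \exp(d_0)$.

Finally, $\Gamma$ is a linear projection of its image under the embedding by $H$. Its ordinary degree is therefore at most $\deg_H\Gamma$. Sum over $s$ and over the classes. ∎

### 5.3 The decoder

Fix distinct $\beta_1,\beta_2,\ldots\in F\setminus\Omega$. Enumerate the sequences $(i_1,\dots,i_B)$ that stop as soon as $\sum_jb^{i_j}\ge k+1$. There are $\ell^{O(n/b)}$ of them. For each one, consider
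$$T=T_{\beta_1,i_1}\times\dots\times T_{\beta_B,i_B}.$$
By Lemma 7, every list element has its jets in some such $T$. By Hermite interpolation from the first $k+1$ coordinates, $P(\alpha)-y_\alpha$ is given by an explicit affine function $u_\alpha$ on $T$.

Let $\mathcal O_t$ be the space of polynomial functions of degree at most $t$ on $T$. The set $T$ has at most $2n$ coordinates. Dimensions add and degrees multiply in products of affine varieties, so Lemma 8 and Fact B give
$$\dim\mathcal O_n\le(Cb)^{O(n/b)}\binom{n+\lfloor12n/b\rfloor}n\le(Cb)^{O(n/b)}.$$

We never list $T$ itself. For each factor, compute the standard monomials of its vanishing ideal in a graded order, and the matrices of multiplication by the coordinates. Products of standard monomials of total degree at most $t$ form a basis of $\mathcal O_t$. We can thus write down the multiplication maps $u_\alpha:\mathcal O_{t-1}\to\mathcal O_t$ within the time bound.

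Now build a binary tree with one level for each $\alpha\in\Omega$. The root carries the dual space $\mathcal O_n^*$. At a node carrying $U\subseteq\mathcal O_t^*$, consider
$$\mu:U\to\mathcal O_{t-1}^*,\qquad(\mu\varphi)(g)=\varphi(u_\alpha g).$$
The child labelled "error" carries the image of $\mu$. The child labelled "agreement" carries the restrictions to $\mathcal O_{t-1}$ of the functionals in $\ker\mu$. Discard zero spaces.

The dimensions of the two children sum to at most $\dim U$. Hence every level has at most $\dim\mathcal O_n$ nodes.

Suppose the jets of $P$ lie in $T$. Evaluation at them is a nonzero functional on every $\mathcal O_t$, and $\mu$ multiplies it by $P(\alpha)-y_\alpha$. So this functional survives along the branch labelled by the true agreement pattern of $P$.

For each leaf with at least $A$ agreements, interpolate through $k+1$ of them and test the result. This finds $\mathcal L$ in time $(Cb)^{O(n/b)}$. ∎

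## 6. Proof of Theorem 3

This section uses only Lemma 5 from above, and its notation is independent.

We may assume that $F$ is finite or algebraically closed, and that $k=\lfloor Rn\rfloor$. Take $\delta<\sqrt R-R$, so that $A>k$ and bounded $n$ can be handled by exhaustive search. Put
$$a=\sqrt{k/n},\qquad\kappa=a(1-a).$$
We choose a large integer $m$, then a large integer $\lambda$, then a small $\delta$, and finally assume that $n$ is large. Constants in $O(\cdot)$ depend only on $R$. Those in $O_m(\cdot)$ may also depend on $m$.

A nonzero $G\in F[x,Y]$ *captures* $P$ if $G(x,P)=0$. It suffices to compute a polynomial of bounded $Y$-degree that captures all of $\mathcal L$, and then factor it.

### 6.1 Heights

For nonzero $Q\in F[x,Y,Y']$, let $w(Q)$ be its $(1,k,k)$-weighted degree. Let $o_\alpha(Q)$ be the $T$-adic valuation of $Q(\alpha+T,\,y_\alpha+Tg_0,\,g_0+Tg_1)$. Define the *height*
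$$h(Q)=w(Q)-a\sum_\alpha o_\alpha(Q).$$
It is additive on products and nonnegative on $F[x]$. Differentiating in $g_1$ shows that $o_\alpha(\partial_{Y'}Q)\ge o_\alpha(Q)-1$. So, if $\partial_{Y'}Q\ne0$,
$$h(\partial_{Y'}Q)\le h(Q)+\kappa n.\tag{9}$$

Call $Q$ *negative* if it is irreducible, has degree at most $\lambda$ in $(Y,Y')$, and satisfies $h(Q)<-n/\lambda^2$.

**Lemma 9.** Let $\delta$ be small in terms of $\lambda$. Given a negative $Q$, one can compute $G$ of bounded $Y$-degree such that every $P\in\mathcal L$ is captured by $G$ or satisfies $Q(x,P,P')=0$.

*Proof.* Write $o_\alpha=o_\alpha(Q)$. The inverse of the substitution defining $o_\alpha$ has denominators dividing $T^2$, and $x-\alpha$ does not divide $Q$. Hence $o_\alpha\le2\lambda$.

Let $S$ be the agreement set of $P$. The polynomial $Q(x,P,P')$ has degree at most $w(Q)$ and at least $\sum_{\alpha\in S}o_\alpha$ zeros. If it is nonzero, then
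$$\sum_{\alpha\in S}o_\alpha\le a\sum_{\alpha\in\Omega}o_\alpha-n/\lambda^2.\tag{10}$$

Use weighted Guruswami–Sudan interpolation with multiplicities $\mu_\alpha=\mu_0-2\lambda^2o_\alpha$, and let $\bar\mu$ be their mean. For a large constant $\mu_0$, the number of conditions is
$$\sum_\alpha\mu_\alpha(\mu_\alpha+1)/2<n(\bar\mu+1)^2/2.$$
There are at least $W^2/(2k)$ monomials in $x,Y$ of weighted degree less than $W$. So there is an interpolant $G$ with $w(G)<an(\bar\mu+1)$.

If (10) holds and $\delta\mu_0\le1$, then $G(x,P)$ has at least
$$\sum_{\alpha\in S}\mu_\alpha\ge an\bar\mu-\delta\mu_0n+2n\ge an(\bar\mu+1)$$
zeros, so it vanishes. ∎

### 6.2 The algorithm

Put $\mu=\lfloor a\lambda\rfloor$. Consider the $F[x]$-span of the monomials $Y^iY'^j$ with $j\le m$ and $i+j\le\lambda$. Let $\mathcal M$ be the submodule on which $o_\alpha\ge\mu$ for every $\alpha$.

Compute a basis $(Q_l)$ of $\mathcal M$ as in Lemma 5, for the weight $w$. Factor each $Q_l$. For each negative factor $Q$, also factor $\partial_{Y'}Q$ if it is nonzero. We can finish if the factors found include any of the following.

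1. **A negative polynomial free of $Y'$.** Multiply it by the polynomial from Lemma 9.
2. **Two non-proportional negative polynomials involving $Y'$.** Multiply their resultant in $Y'$ by the two polynomials from Lemma 9.
3. **A negative $Q$ involving $Y'$, with $\partial_{Y'}Q=0$.** Every solution of $Q=0$ also satisfies $\partial_xQ+Y'\partial_YQ=0$. If $Q\in F[x,Y,Y'^p]$ divided this polynomial, it would divide both partial derivatives. They would then vanish, making $Q$ a $p$-th power. So the two equations are coprime. Eliminate $Y'$ and use Lemma 9.

All these steps are linear algebra or factorization in at most three variables, so they have the claimed running time [17].

**Suppose from now on that none of the three cases occurs.** We will reach a contradiction.

**Lemma 10.** There is a negative factor $Q=vY'-u$, with coprime $u,v\in F[x,Y]$ and $v\ne0$, such that $h(Q)+\kappa n\le n/(2m)$. Every irreducible factor of $v$ over $\overline F$ has height at least $-n/\lambda^2$.

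*Proof.* We first count the conditions at $\alpha$. Put $T=x-\alpha$ and $s=Y-y_\alpha$, and consider forms of degree $d$ in $(s,Y')$. The elements
$$T^{\max(0,\mu-d-j)}\,s^{d-j}(s-TY')^j,\qquad0\le j\le\min(m,d),$$
have $o_\alpha\ge\mu$. They are triangular in the monomial basis, so they span a submodule of codimension $\sum_j\max(j,\mu-d)$. For $d\ge\mu+m$ there are no conditions. The number of conditions at $\alpha$ is therefore at most
$$c=\tfrac{m+1}2\big(\mu^2-(m-1)\mu\big)+O_m(1).$$

The rank of $\mathcal M$ is $r=(m+1)(\lambda+1-m/2)$. The degrees $i+j$ of the allowed monomials sum to $\frac{m+1}2(\lambda^2+\lambda)+O_m(1)$. Lemma 5 gives
$$\frac1n\sum_lh(Q_l)\le c+a^2\tfrac{m+1}2(\lambda^2+\lambda)-a\mu r+O_m(1)=-\tfrac{m^2-1}2\kappa\lambda+O_m(1).\tag{11}$$

Each $Q_l$ has at most $\lambda$ irreducible factors outside $F[x]$. So the factors that are not negative contribute at least $-r/\lambda=-O_m(1)$ to the left side of (11). Thus there is a negative factor $Q$. By our supposition, it is unique up to scalars, has $Y'$-degree $m_0\ge1$, and satisfies $\partial_{Y'}Q\ne0$. Write $h(Q)=-\sigma n$.

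The $Q_l$ are independent over $F(x)$. Hence at most $(\lambda+1)\max(0,m+1-tm_0)$ of them are divisible by $Q^t$. Summing over $t\ge1$, the factor $Q$ occurs at most $(\lambda+1)m(m+1)/(2m_0)$ times in total. For large $\lambda$, (11) now gives
$$\sigma\ge m_0\kappa(1-2/m).$$

On the other hand, $\partial_{Y'}Q$ has no negative factor, so its height is at least $-n/\lambda$. By (9), $\sigma\le\kappa+1/\lambda$. Hence $m_0=1$, and $\kappa-\sigma\le2\kappa/m\le1/(2m)$.

Finally, $v=\partial_{Y'}Q$ has no negative factor. Conjugate factors over $\overline F$ have equal heights, which gives the last assertion. ∎

### 6.3 The equation as a vector field on a surface

Work over $\overline F$. Compactify the $(x,Y)$-plane as the Hirzebruch surface with coordinates $(1/x,\,Y/x^k)$ at $x=\infty$. Blow up the $n$ points $(\alpha,y_\alpha)$ to obtain $X$, with projection $\pi:X\to\mathbb P^1$ given by $x$.

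Let $f$ be the class of a fibre, $H$ the pullback of the class of $\{Y=0\}$, and $E_\alpha$ the exceptional curves. Let $C_\infty\sim H-kf$ be the curve $Y=\infty$. Then
$$H^2=k,\qquad H\cdot f=1,\qquad K_X=-2H+(k-2)f+\sum E_\alpha,\qquad c_2(X)=n+4.$$
The fibre over $\alpha$ consists of $E_\alpha$ and one other component. They meet at a *node*, where $d\pi=0$.

Put $N=H-a\sum E_\alpha$. Then $N\cdot C_\infty=0$, and every component of a fibre has $N$-degree at least $\min(a,1-a)$. The strict transform of an irreducible curve $G(x,Y)=0$ has $N$-degree $h(G)$.

For a divisor $D$, write
$$\nu=D\cdot f,\qquad i_\alpha=D\cdot E_\alpha,\qquad j_\alpha=\nu-i_\alpha,\qquad e_\alpha=i_\alpha-a\nu,$$
$$\psi_\alpha=(1-a)^2i_\alpha+a^2j_\alpha=\nu\kappa+(1-2a)e_\alpha.$$
Expanding $D$ in the basis $H,f,E_\alpha$, and using $k=a^2n$, gives
$$\begin{aligned}D\cdot C_\infty&=N\cdot D+a\sum e_\alpha,\\ D^2&=2\nu\,N\cdot D-\sum e_\alpha^2,\\ K_X\cdot D&=\sum\psi_\alpha-2N\cdot D-2\nu.\end{aligned}\tag{12}$$

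Consider the rational vector field $\xi=v\partial_x+u\partial_Y$. Let $L$ be its divisor of poles minus its divisor of zeros. Then $\xi$ is a section of $T_X(L)$ with isolated zeros. Since $u$ and $v$ are coprime, $L$ is supported on $C_\infty$, the fibre at infinity, and the $E_\alpha$.

Along the fibre at infinity, $\partial_x$ is regular and $\partial_Y$ vanishes to order $k$. So $\xi$ has a pole of order at most $w(Q)-k$ there.

Along $E_\alpha$, use the coordinates $T=x-\alpha$ and $g_0=(Y-y_\alpha)/T$. Then $\xi(T)=v$ and $\xi(g_0)=(u-g_0v)/T$. The substitution defining $o_\alpha$ turns $Q$ into $(g_0v-u)+Tvg_1$. So $\xi$ vanishes to order at least $o_\alpha(Q)-1$ along $E_\alpha$.

Together with Lemma 10, these bounds give
$$N\cdot L\le h(Q)+\kappa n\le n/(2m).$$

Let $Z\sim L+2f$ be the effective divisor of zeros of $d\pi(\xi)$. It contains every node. Its horizontal components are the factors of $v$, of which there are at most $\lambda$ counted with multiplicity, and possibly $C_\infty$. By Lemma 10, the components of negative $N$-degree contribute at least $-n/\lambda$ in total. With $\eta=1/m$, it follows that
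$$|N\cdot Z'|\le\eta n\qquad\text{whenever }0\le Z'\le Z.\tag{13}$$

Call $\alpha$ *good* if $Z$ contains neither component of its fibre. Applying (13) to the vertical part of $Z$ shows that all but $O(\eta n)$ points are good.

From now on, $\nu,i_\alpha,j_\alpha,e_\alpha,\psi_\alpha$ refer to $Z$. For good $\alpha$, the horizontal part of $Z$ passes through the node, so $i_\alpha,j_\alpha\ge1$.

The number of zeros of $\xi$, counted with multiplicity, is
$$c_2(T_X(L))=n+4-K_X\cdot L+L^2\ge0.$$
Equivalently, $K_X\cdot Z-Z^2\le n-4\nu$. By (12) and (13),
$$\sum_\alpha(\psi_\alpha+e_\alpha^2)\le n+2(\nu+1)\eta n.$$
Completing the square gives $\psi_\alpha+e_\alpha^2\ge(\nu+1)\kappa-1/4$. Hence $\nu=O(1)$, and
$$(\nu+1)\kappa\le5/4+O(\eta),\tag{14}$$
$$\sum_{\alpha\text{ good}}(\psi_\alpha+e_\alpha^2)\le n+O(\eta n).\tag{15}$$

### 6.4 The contradiction

**Case A: every horizontal component of $Z$ is separable over $\mathbb P^1$.** Let $Z^\circ$ be the reduced horizontal part of $Z$. If $g$ is a local equation of $Z^\circ$, the map $\omega\mapsto\omega\wedge dg/g$ on $\pi^*\Omega_{\mathbb P^1}$ defines a section of $\mathcal O(K_X+Z^\circ+2f)$ on $Z^\circ$.

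By separability, this section is nonzero on each component. It vanishes at the node of every good fibre, because $d\pi=0$ there. Therefore
$$(K_X+Z^\circ+2f)\cdot Z^\circ\ge n-O(\eta n).$$

Apply (12) and (13) to $Z^\circ$. Its values of $\psi_\alpha$ are at most those of $Z$ at good $\alpha$, and are $O(1)$ elsewhere. We obtain
$$\sum_{\alpha\text{ good}}\psi_\alpha\ge n-O(\eta n).$$

Comparing with (15), the sums over good $\alpha$ satisfy $\sum e_\alpha^2=O(\eta n)$ and $\sum\psi_\alpha=n+O(\eta n)$. By Cauchy–Schwarz, $\nu\kappa=1+O(\sqrt\eta)$.

Choose a good $\alpha$ with $e_\alpha=O(\sqrt\eta)$. Then
$$i_\alpha j_\alpha=\nu^2\kappa+O(\sqrt\eta)=i_\alpha+j_\alpha+O(\sqrt\eta).$$
For small $\eta$, integrality forces $i_\alpha j_\alpha=i_\alpha+j_\alpha$, so $i_\alpha=j_\alpha=2$. Thus $a=1/2+O(\sqrt\eta)$. For large $m$, this contradicts $R\ne1/4$.

**Case B: some horizontal component $Z_1$ is inseparable over $\mathbb P^1$.** Then $p>0$, and $p$ divides $Z_1\cdot f$. So $\nu\ge p$. Under hypothesis (1), this contradicts (14).

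Under hypothesis (2), put $t=2a-1$. Then $t\le0.265$, and $t$ is bounded away from $0$ in terms of $R$. Since $\kappa=(1-t^2)/4>0.23$, (14) gives $\nu\le4$.

If $\nu=4$, then for good $\alpha$ we have $\iota=i_\alpha-2\in\{-1,0,1\}$ and
$$\psi_\alpha+e_\alpha^2=1+5t^2-5t\iota+\iota^2\ge1+\min(5t^2,\,0.02).$$
This contradicts (15). So $\nu\le3$ and $Z_1\cdot f=2$.

The remaining horizontal part of $Z$ is then empty or a section, and a section passes through no node. Hence $Z_1$ passes through the node of every good fibre, and $Z_1\cdot E_\alpha=1$ there. By (12) and (13),
$$Z_1\cdot C_\infty=a(1-2a)n+O(\eta n)<0.$$
This is impossible for two distinct irreducible curves.

Both cases are contradictory, so the algorithm of §6.2 always finishes. ∎
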